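\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\E{\operatorname{\mathbb E}}
\renewcommand\P{\operatorname{\mathbb P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\dtv{d_{\mathrm{TV}}}
\newcommand\dH{d_{\mathrm H}}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\pp{\mathbf p}
\newcommand\eps{\varepsilon}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\norm[1]{\|#1\|}

\begin{document}

\title[Fast simultaneous couplings]
{Fast simultaneous couplings of random graphs and other product measures}
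\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple all product measures on $\Sigma^N$, and in particular all random
graphs with independent edges, so that each sample is computed from a common
seed in time $N^{1+o(1)}$, and any two samples differ with probability at most
a constant times the total variation distance between their laws. For
arbitrary measures with computable conditional probabilities we obtain a bound
by the Hellinger distance, in quasi-polynomial time.

One consequence is an almost linear time version of the rounding scheme of
Kindler, O'Donnell, Rao and Wigderson, and thus a tiling of $\bbR^N$ with
surface area $O(\sqrt N)$ whose cells can be located efficiently. The existence
of such a tiling was left open by Hopkins, Impagliazzo, Kane, Liu and Ye.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Two random structures whose laws are close in total variation can be coupled
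so that they are usually equal. The standard coupling depends on both laws.
This paper is about couplings that treat a whole family of laws at once, and
about the time needed to carry them out.

\begin{definition}
A \emph{simultaneous coupling} of a family of probability measures consists of
a random \emph{seed} $\omega$ and, for each $P$ in the family, a function
$X(P)=X(P,\omega)$ of the seed that has law $P$.
\end{definition}

In computer science this is called correlated sampling. Always
$\P(X(P)\ne X(Q))\ge\dtv(P,Q)$, and the aim is to come close to equality for
all pairs. There are two classical constructions.

\begin{example}\label{Eedge}
Let $G(n,\pp)$ be the random graph on $[n]=\{1,\dots,n\}$ with independent
edges, where $ij$ has probability $p_{ij}$. Take independent uniform variables
$U_{ij}\in(0,1)$ and include $ij$ when $U_{ij}<p_{ij}$. This coupling is
simultaneous and fast, and
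\begin{equation}\label{edge}
 \P\bigl(G(n,\pp)\ne G(n,\pp')\bigr)\le\sum_{i<j}|p_{ij}-p'_{ij}|.
\end{equation}
It is far from optimal. Janson \cite[Theorem 2.2]{Janson} showed that the total
variation distance between the two graphs tends to $0$ if and only if
$\sum_{i<j}\rho(p_{ij},p'_{ij})\to0$, where
\[
 \rho(p,p')=\bigl(\sqrt p-\sqrt{p'}\bigr)^2
 +\bigl(\sqrt{1-p}-\sqrt{1-p'}\bigr)^2 .
\]
When all edges have the same probability, he improves on \eqref{edge}
explicitly by coupling the numbers of edges first, and he points out the lack
of an explicit construction for unequal probabilities
\cite[Example 1.5]{Janson}. For one given pair of models, rejection sampling
provides one. However, one graph is then generated with knowledge of the other
model, which is not needed in \eqref{edge}.
\end{example}

\begin{example}\label{Erace}
On a finite set $\cA$, take independent standard exponential variables $T_a$,
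$a\in\cA$, and let $X(P)$ be the point $a$ that minimizes $T_a/P(a)$. This
\emph{race} is a simultaneous coupling of all laws on $\cA$, and
\begin{equation}\label{race}
 \P(X(P)\ne X(Q))\le\frac{2d}{1+d},\qquad d=\dtv(P,Q).
\end{equation}
See Angel and Spinka \cite{AS}; the result and its variants go back to Broder
\cite{Broder}, Kleinberg and Tardos \cite{KT} and Holenstein \cite{Hol}. For a
vector of $N$ indicators, the race has $2^N$ contestants.
\end{example}

The obvious compromise gains little. Let $P$ be the law of $N$ fair bits, and
let $Q$ be a product measure with probabilities $\frac12\pm\delta$, where
$\delta\le N^{-1/2}$. Then $\dtv(P,Q)$ is of order $\delta\sqrt N$. If we run
separate races in blocks of $b$ coordinates, the samples differ with
probability of order $\min(1,\delta N/\sqrt b)$. In polynomial time we can
afford only $b=O(\log N)$.

Our main result is that no compromise is needed. All product measures have a
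simultaneous coupling that is almost as fast as the one in
Example~\ref{Eedge} and almost as good as the one in Example~\ref{Erace}.

The same obstacle is known in geometry. Following Raz \cite{Raz}, Kindler,
O'Donnell, Rao and Wigderson \cite{KORW} constructed a random rounding of
$\bbR^N$ to $\bbZ^N$ that separates $x$ and $y$ with probability
$O(\norm{x-y}_2)$. It yields a body that tiles space by $\bbZ^N$, as the cube
does, but has surface area $O(\sqrt N)$, as the ball does. (See also
\cite{BHHRRS} for the role of the Hellinger distance here, and Naor and Regev
\cite{NR} for convex tiles.) Rounding a single point in this way takes
exponential time. Hopkins, Impagliazzo, Kane, Liu and Ye \cite{HIKLY} showed
that locating points in such tilings is computationally equivalent to
replicable mean estimation with the optimal number of samples, and left open
whether either can be done in polynomial time. We know of no later solution.
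Corollary~\ref{Cround} and Example~\ref{Emean} give one.

The idea is to postpone all decisions. A block of coordinates does not choose
its value; it keeps a short weighted list of candidates. The lists of two
neighbouring blocks are multiplied together and then pruned, and a single race
is run at the end. The pruning must be unbiased and must vary slowly with the
measure. We show that lists of length $e^{O(R)}$ can be maintained at the cost
of a factor only $1+O(R^{-2})$ in Fisher information. Since there are
$\log_2N$ levels, $R$ of order $\sqrt{\log N}$ is enough.

Several ingredients are borrowed. Merging and resampling weighted lists along a
tree is the divide-and-conquer Monte Carlo method of Lindsten et al.\
\cite{Lindsten}. Keeping the leaders of a race, with the next one as a
threshold, is the device of priority sampling \cite{DLT}. Cutting off slowly so
that the loss is quadratic is the idea behind \cite{Raz,KORW}; we apply it to
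the logarithm of a weight. The new step is the pruning estimate,
Lemma~\ref{Lprune}, together with its iteration.

The results are stated in Section~\ref{S:results} and applied in
Section~\ref{S:ex}. Section~\ref{S:races} studies a single race, and
Section~\ref{S:pf} contains the construction and the proofs. The letter $C$
denotes absolute constants, which may differ between occurrences. We have not
tried to make them small.

\section{Results}\label{S:results}

Let $\Sigma$ be an alphabet with $q\ge2$ letters, and let $N\ge3$. We write
$\eps_N$ for quantities that depend only on $N$ and are $O(1/\log\log N)$. The
Hellinger integral and distance are
\[
 H(P,Q)=\sum_x\sqrt{P(x)Q(x)},\qquad \dH(P,Q)=\bigl(1-H(P,Q)\bigr)^{1/2}.
\]
Recall that $\dH^2\le\dtv\le\sqrt2\,\dH$ and that $H$ is multiplicative for
product measures; see \cite[Section 4]{Janson}.

A measure $P$ on $\Sigma^N$ is given to an algorithm through its conditional
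probabilities $P(x_i\mid x_1\cdots x_{i-1})$, to any requested number of
digits. We say that a simultaneous coupling \emph{runs in time $T$} if the seed
consists of independent fair bits and one algorithm, given any $P$ in the family
and any $\eta\in(0,1/e)$, returns $X(P)$ with probability at least $1-\eta$
after at most $T\log^C(1/\eta)$ bit operations on a random access machine.
Reading the seed is included in the time. The coupling itself is exact; $\eta$
only accounts for finite precision.

\begin{theorem}\label{T1}
The product measures on $\Sigma^N$ have a simultaneous coupling that runs in
time $q^CN^{1+o(1)}$ and satisfies
\begin{equation}\label{t1}
 \P\bigl(X(P)\ne X(Q)\bigr)\le(2+\eps_N)\,\dtv(P,Q)+C\,\dtv(P,Q)^2
\end{equation}
for all product measures $P$ and $Q$. In particular, the left-hand side is at
most $C\dtv(P,Q)$.
\end{theorem}

\begin{remark}
For large alphabets the factor $2$ cannot be lowered, whatever the running
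time; cf.\ \cite{AS,BGHKRS}. Let one coordinate be uniform on
$\Sigma\setminus\{a\}$ and let the others be constant. These $q$ measures have
pairwise distance $d=1/(q-1)$. Their samples cannot all be equal, so at least
$q-1$ of the $\binom q2$ pairs differ. Hence some pair differs with probability
at least $2/q=2d/(1+d)$.
\end{remark}

Independence is needed for the speed and for the sharp bound \eqref{t1}, but
not for the construction.

\begin{theorem}\label{T2}
The family of all probability measures on $\Sigma^N$ has a simultaneous
coupling that runs in time $q^C\exp(C\log^{5/3}N)$ and satisfies
\begin{equation}\label{t2}
 \P\bigl(X(P)\ne X(Q)\bigr)\le\bigl(\pi/\sqrt2+\eps_N\bigr)\,\dH(P,Q).
\end{equation}
For the family of laws of Markov chains on $\Sigma$, not necessarily
homogeneous, the same bound is attained in time $q^CN^{1+o(1)}$.
\end{theorem}

\begin{remark}\label{Rpar}
The proofs allow other trade-offs; see Remark~\ref{Rpar2}. With a larger
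constant in \eqref{t2}, the exponent $5/3$ may be replaced by $3/2$. For each
$\delta>0$, polynomial time suffices for the bound $CN^\delta\dH(P,Q)$. We do
not know whether $C\dH(P,Q)$ can be attained in polynomial time for all
measures.
\end{remark}

For random graphs we obtain explicit couplings in the whole range of
\cite[Theorems 2.2(i) and 2.9(i)]{Janson}.

\begin{corollary}\label{Cgraph}
All the random graphs $G(n,\pp)$ can be generated from one seed, each in time
$n^{2+o(1)}$, so that the following hold as $n\to\infty$.
\begin{enumerate}
\item[(i)] For deterministic $\pp$ and $\pp'$, the two graphs are equal with
probability tending to $1$ if and only if the total variation distance between
their laws tends to $0$.
\item[(ii)] If $(\pp,\pp')$ is random and independent of the seed, and
$\sum_{i<j}\rho(p_{ij},p'_{ij})\to0$ in probability, then the two graphs are
equal with probability tending to $1$.
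\end{enumerate}
\end{corollary}

The geometric consequence is as follows. Surface area means perimeter in the
sense of De Giorgi.

\begin{corollary}\label{Cround}
There is a random map $r:\bbR^N\to\bbZ^N$, which can be evaluated from the seed
in time $N^{1+o(1)}$ in the sense above, such that $\norm{r(x)-x}_\infty<1$ and
$r(x+z)=r(x)+z$ for all $x\in\bbR^N$ and $z\in\bbZ^N$, and
\begin{equation}\label{round}
 \P\bigl(r(x)\ne r(y)\bigr)\le(2\pi+\eps_N)\norm{x-y}_2,
 \qquad x,y\in\bbR^N.
\end{equation}
The integer translates of $F=r^{-1}(0)\subset(-1,1)^N$ tile $\bbR^N$, and the
expected surface area of $F$ is at most $C\sqrt N$.
\end{corollary}

Apart from the running time and the term $\eps_N$, this is the theorem of
\cite{KORW}. Since $F$ has volume $1$, the order $\sqrt N$ is optimal by the
isoperimetric inequality.

\section{Examples}\label{S:ex}

\begin{example}
Let $\hat p_{ij}=\kappa(x_i,x_j)/n$, where $\kappa$ is a nonnegative kernel and
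the types $x_i$ are random. Three common inhomogeneous random graphs use the
edge probabilities
\[
 \min(\hat p_{ij},1),\qquad 1-e^{-\hat p_{ij}},\qquad
 \hat p_{ij}/(1+\hat p_{ij}).
\]
For $\hat p_{ij}\le\frac12$, the value of $\rho$ for any two of these is
$O(\hat p_{ij}^3)$; cf.\ \cite[Example 3.1]{Janson}. Suppose that
$\sum_{i<j}\hat p_{ij}^3\to0$ in probability. By Corollary~\ref{Cgraph}(ii),
the three models then return the same graph with probability tending to $1$
when they are given the same types and the same seed. The coupling in
Example~\ref{Eedge} fails to do this even for a positive constant kernel.
\end{example}

\begin{example}
Give the $N$ edges of a connected graph conductances $e^{\lambda_e}$, and
choose a spanning tree with probability proportional to the product of its
conductances. The conditional edge probabilities are ratios of determinants, so
Theorem~\ref{T2} applies.

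Move $\lambda$ to $\lambda+\delta$ along a segment. The Fisher information of
this path is the variance of the sum of $\delta_e$ over the tree. The tree is a
determinantal process with a symmetric projection kernel $K$ \cite{BP}, so this
variance equals
\[
 \sum_e\delta_e^2K_{ee}-\sum_{e,f}\delta_e\delta_fK_{ef}^2\le\norm\delta_2^2,
\]
because the matrix $(K_{ef}^2)$ is positive semidefinite. Hence the Hellinger
distance between the two trees is at most $\norm\delta_2$, and our samples
differ with probability at most $C\norm\delta_2$.
\end{example}

\begin{example}\label{Emean}
A randomized estimator is \emph{$\alpha$-replicable} \cite{ILPS} if two runs on
independent samples, with the same seed, give exactly the same answer with
probability at least $1-\alpha$. Consider a distribution on $\bbR^N$ with mean
$\mu$ and covariance matrix at most the identity. Let $\bar Y$ be the mean of
$m$ observations, and put
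\[
 \hat\mu=\tfrac\delta2\,r\bigl(2\bar Y/\delta\bigr).
\]
We have $\E\norm{\bar Y-\mu}_2^2\le N/m$. By \eqref{round}, two runs differ with
probability at most $C\delta^{-1}\sqrt{N/m}$. Also,
$\norm{\hat\mu-\mu}_\infty\le\delta$ except with probability at most
$4N/(m\delta^2)$.

Thus $m=CN/(\alpha\delta)^2$ observations give an $\alpha$-replicable estimator
with $\ell_\infty$ error at most $\delta$, except with probability $\alpha$.
Replacing $\delta$ by $\delta/\sqrt N$, we see that $m=CN^2/(\alpha\delta)^2$
suffices for $\ell_2$ error $\delta$. Up to logarithmic factors this is the
optimal sample size found in \cite{HIKLY}, and here the running time is almost
linear in the size of the data.
\end{example}

\begin{example}
The cells of $x\mapsto r(2\sqrt N\,x)$ have Euclidean diameter at most $1$, and
they separate $x$ from $y$ with probability at most $C\sqrt N\norm{x-y}_2$.
Charikar, Chekuri, Goel, Guha and Plotkin \cite{CCGGP} showed that $\sqrt N$ is
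the best possible order for such a random partition, and attained it by
carving out random balls. Corollary~\ref{Cround} attains it on all of $\bbR^N$
with almost linear time for each point.
\end{example}

\section{More on races}\label{S:races}

Let $\cA$ be a finite set of \emph{labels}. A \emph{table} on $\cA$ is a family
of independent Poisson processes $T_{a,1}<T_{a,2}<\cdots$, $a\in\cA$, of rate
$1$. Given a probability vector $w$ on $\cA$, arrange the numbers $T_{a,j}/w_a$
with $w_a>0$ in increasing order $S_1<S_2<\cdots$, and write
$S_k=T_{a_k,j_k}/w_{a_k}$. By the superposition and marking properties of
Poisson processes:
\begin{equation}\label{poisson}
 \begin{gathered}
 (S_k)\text{ is a Poisson process of rate }1,\\
 a_1,a_2,\dots\text{ are i.i.d.\ with law $w$, and independent of }(S_k).
 \end{gathered}
\end{equation}
The \emph{winner} is $W(w)=a_1$. For each fixed $w$, ties have probability $0$.
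Here and below we use any fixed measurable rule when a tie occurs.

A \emph{path} is a Lipschitz map $t\mapsto w(t)$ from a compact interval to the
probability vectors on $\cA$. Let $t$ be an interior point at which it is
differentiable. Then $\dot w_a=0$ whenever $w_a=0$. On the support of $w$ we
define the \emph{score} $\sigma(a)=\dot w_a/w_a$, which has mean $0$ under $w$.
Suppressing $t$, we put
\[
 I(w)=\Var_w\sigma,\qquad
 \Gamma(w)=\tfrac12\sum_{a,b}w_aw_b\,|\sigma(a)-\sigma(b)|.
\]
Thus $I$ is the Fisher information. For every function $f$ on $\cA$, the
triangle and Cauchy--Schwarz inequalities give
\begin{equation}\label{gamma}
 \Gamma(w)\le\sum_aw_a|f(a)|+\Bigl(\tfrac12\Var_w(\sigma-f)\Bigr)^{1/2}.
\end{equation}

The first lemma is a local form of \eqref{race}.

\begin{lemma}\label{Lwin}
For a path on $[t_0,t_1]$,
\[
 \P\bigl(W(w(t_0))\ne W(w(t_1))\bigr)\le\int_{t_0}^{t_1}\Gamma(w(t))\,dt.
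\]
\end{lemma}

\begin{proof}
Consider first two vectors $w$ and $w'$, and a label $a$ with $w_a,w'_a>0$. It
wins both races when $T_{b,1}>T_{a,1}\max(w_b/w_a,w'_b/w'_a)$ for all $b\ne a$.
This has probability $w_a/(1+D)$, where
\[
 1+D=\sum_b\max(w_b,\,w_aw'_b/w'_a)\ge w_a/w'_a .
\]
Hence
\[
 \P\bigl(W(w)=a\ne W(w')\bigr)=\frac{w_aD}{1+D}\le w'_aD
 =\sum_b(w_aw'_b-w_bw'_a)_+ .
\]
The last sum is an upper bound also when $w_a=0$ or $w'_a=0$. Summing over $a$,
\[
 \P\bigl(W(w)\ne W(w')\bigr)\le\tfrac12\sum_{a,b}|w_aw'_b-w_bw'_a|.
\]
For $w=w(s)$ and $w'=w(s+h)$, the right-hand side is at most
$\int_s^{s+h}\Gamma(w(t))\,dt+O(h^2)$. Sum over a partition of $[t_0,t_1]$ and
let its mesh tend to $0$.
\end{proof}

We now define the pruning. Let $R\ge2$ and $M=\lceil e^{3R}\rceil$. Put
\[
 \psi(s)=\begin{cases}\min(s,\,2R-s),&0\le s\le2R-1,\\
 e^{(2R-1-s)/2},&s\ge2R-1,\end{cases}
\]
and
\[
 g(u)=\frac{\psi(\log(1/u))^2}{u},\qquad
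 \theta(u)=-\frac{(ug(u))'}{g(u)},\qquad 0<u<1,
\]
with $g(u)=0$ for $u\ge1$. The function $g$ is Lipschitz, is constant near $0$,
and satisfies $(1-u)^2\le g(u)\le e^{2R}$ on $(0,1)$. With $s=\log(1/u)$ we have
$\theta=2\psi'(s)/\psi(s)$, and this substitution gives
\begin{equation}\label{ints}
 \begin{gathered}
 \bar g:=\int_0^1g=\int_0^\infty\psi^2\in[R^3/3,\,R^3],\qquad
 \int_0^1g\theta^2=4\int_0^\infty(\psi')^2\le8R,\\
 \int_0^1g\theta=0,\qquad \int_0^1g|\theta|=2R^2 .
 \end{gathered}
\end{equation}

\begin{definition}\label{Dprune}
Given $w$ and a table, let, for $1\le k\le M$,
\[
 U_k=\frac{S_k}{S_{M+1}},\qquad Z=\sum_{k=1}^Mg(U_k),\qquad
 v_k=\frac{g(U_k)}Z,\qquad\theta_k=\theta(U_k).
\]
The \emph{pruned vector} $\Phi_R(w)$ is the probability vector on
$\cA\times[M]$ that gives weight $v_k$ to $(a_k,j_k)$, $1\le k\le M$.
\end{definition}

A survivor is named by its place $(a_k,j_k)$ in the table and not by its rank
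$k$. So it keeps its name as $w$ varies, and it enters and leaves the list with
weight $0$. If $g(u)$ were $1/u$, its weight would be proportional to $w_{a_k}$
and its score would be unchanged up to a constant. The function $\theta$
measures the departure from this ideal.

\begin{lemma}\label{Lb}
The numbers $b_1=\E\sum_kv_k\theta_k$ and $b_2=\E\sum_kv_k\theta_k^2$ satisfy
\[
 \beta:=|b_1|+2b_2\le C/R^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{poisson}, the $U_k$ are the order statistics of $M$ independent
uniform variables. The sums are symmetric, so we may take the $U_k$ to be
independent and uniform. Let $Z'=Z-g(U_1)$, which is independent of $U_1$. We
claim that
\begin{equation}\label{neg}
 \E(Z')^{-2}\le C(M\bar g)^{-2}.
\end{equation}
Since $0\le g\le e^{2R}$ and $(M-1)\bar g\ge e^{3R}$, Chernoff's inequality
gives
\[
 \P\bigl(Z'\le\tfrac12(M-1)\bar g\bigr)\le\exp(-e^R/8).
\]
Since $g(u)\ge(1-u)^2$ and $Z'$ has at least nine terms, $\P(Z'\le z)\le
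z^{9/2}$, and so $\E(Z')^{-4}\le C$. By the Cauchy--Schwarz inequality, the
event in the last display contributes at most $C\exp(-e^R/16)\le
C(M\bar g)^{-2}$ to $\E(Z')^{-2}$. This proves \eqref{neg}.

By \eqref{ints} and \eqref{neg},
\[
 b_2\le M\,\E\bigl[g(U_1)\theta(U_1)^2\bigr]\,\E(Z')^{-1}\le CR/\bar g\le C/R^2 .
\]
Since $\int g\theta=0$, we have
$b_1=M\E\bigl[g(U_1)\theta(U_1)(1/Z-1/Z')\bigr]$. Here
$|1/Z-1/Z'|\le e^{2R}(Z')^{-2}$, and therefore
\[
 |b_1|\le M\cdot2R^2\cdot e^{2R}\cdot C(M\bar g)^{-2}\le Ce^{-R}.\qedhere
\]
\end{proof}

A function $f$ on $\cA$ is regarded as a function on $\cA\times[M]$ by
$f(a,j)=f(a)$.

\begin{lemma}\label{Lprune}
Let $w'=\Phi_R(w)$.
\begin{enumerate}
\item[(i)] The vector $w'$ has at most $M$ nonzero entries, and
$\E\sum_jw'_{a,j}=w_a$. For fixed $w$, almost surely $\Phi_R$ is continuous
at $w$.
\item[(ii)] If $w(t)$ is a path, then almost surely so is $w'(t)$.
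\item[(iii)] Suppose that the path $w$ is differentiable at the interior point
$t$, with score $\sigma$. Then almost surely so is $w'$, and its score is
\begin{equation}\label{score}
 \sigma'(a_k,j_k)=\sigma(a_k)+\theta_k\bigl(\sigma(a_k)-\sigma(a_{M+1})\bigr)+c,
\end{equation}
where $c$ does not depend on $k$. For every function $f$ on $\cA$,
\begin{equation}\label{var}
 \E\Var_{w'}(\sigma'-f)\le(1+\beta)\Var_w(\sigma-f)+\beta I(w).
\end{equation}
In particular,
\begin{equation}\label{info}
 \E I(w')\le(1+2\beta)I(w).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i): By \eqref{poisson}, each $a_k$ has law $w$ and is independent of
$v_1,\dots,v_M$, whose sum is $1$. This gives the expectation. Continuity holds
whenever there are no ties.

(ii): Let $V_{a,j}(t)=w_a(t)/T_{a,j}$ for $j\le M+1$, and let $V(t)$ be the
$(M+1)$-th largest of these numbers. Then $V$ is Lipschitz and bounded away
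from $0$. Before normalization, the weight of $(a,j)$ is
$g\bigl(V/\max(V_{a,j},V)\bigr)$, which is Lipschitz in $t$. By compactness it
remains to show that almost surely $Z(t)>0$ for every $t$.

If $Z(t)=0$, the $M+1$ largest of the $V_{a,j}(t)$ are equal. Then, for three
distinct labels $a,b,b'$, the vector $(T_{a,1},T_{b,1},T_{b',1})$ is a multiple
of $(w_a(t),w_b(t),w_{b'}(t))$. As $t$ and the multiplier vary, these multiples
form a locally Lipschitz image of a subset of $\bbR^2$, which is a null set in
$\bbR^3$. So this happens with probability $0$.

(iii): Almost surely there are no ties at $t$, and $g$ is smooth near each
$U_k$. The first $M+1$ pairs $(a_k,j_k)$ are then constant near $t$, and
$\frac d{dt}\log S_k=-\sigma(a_k)$. Since $-ug'(u)/g(u)=1+\theta(u)$,
\[
 \frac d{dt}\log g(U_k)=(1+\theta_k)\bigl(\sigma(a_k)-\sigma(a_{M+1})\bigr).
\]
This is \eqref{score}, with $c=-\sigma(a_{M+1})-\dot Z/Z$.

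Let $\nu$ be $\sigma-f$ minus its mean under $w$. A variance is at most the
second moment about any constant, so
\[
 \Var_{w'}(\sigma'-f)\le
 \sum_{k=1}^Mv_k\Bigl(\nu(a_k)+\theta_k\bigl(\sigma(a_k)-\sigma(a_{M+1})\bigr)\Bigr)^2 .
\]
By \eqref{poisson}, the right-hand side has expectation
\[
 \Var_w\nu+2b_1\Cov_w(\nu,\sigma)+2b_2I(w).
\]
Now \eqref{var} follows from $2|\Cov_w(\nu,\sigma)|\le\Var_w\nu+I(w)$. Taking
$f=0$ gives \eqref{info}.
\end{proof}

The last lemma shows that two close product measures are joined by a path of
product measures that is almost as short as possible. Norms of signed measures
are $\ell_1$ norms, so that $\norm{P-Q}=2\dtv(P,Q)$. The proof uses the
standard device of decoupling by a random partition.

\begin{lemma}\label{Lpath}
Let $P=\prod_iP^i$, $Q=\prod_iQ^i$ and $P_t=\prod_i\bigl((1-t)P^i+tQ^i\bigr)$.
If $d=\dtv(P,Q)<1/64$, then
\[
 \int_0^1\norm{\dot P_t}\,dt\le2d+Cd^2 .
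\]
\end{lemma}

\begin{proof}
Let $m(t)=\norm{\dot P_t}$ and $m_0=m(0)$. For $D\subseteq[N]$, let $P_t^D$ be
the marginal of $P_t$ on $D$; then $\norm{\dot P_t^D}\le m(t)$. Each factor of
$P_t$ is linear in $t$, so $\ddot P_t$ is a sum over ordered pairs $i\ne j$ of
differentiated factors. If $D$ is a uniformly random set, then $i\in D$ and
$j\notin D$ with probability $1/4$. Hence
\[
 \ddot P_t=4\E_D\bigl[\dot P_t^D\times\dot P_t^{[N]\setminus D}\bigr],
 \qquad\norm{\ddot P_t}\le4m(t)^2 .
\]
Thus $m'\le4m^2$ almost everywhere, and
\begin{equation}\label{mt}
 m(t)\le\frac{m_0}{1-4m_0t}\le2m_0\qquad\text{when } t\le1,\ m_0t\le\tfrac18 .
\end{equation}
Replacing each coordinate independently, with probability $1-t$, by a fresh
sample from $P^i$ maps $P$ to $P$ and $Q$ to $P_t$. So, for $t$ as in
\eqref{mt}, Taylor's formula gives
\[
 2d\ge\norm{P_t-P_0}\ge m_0t-8m_0^2t^2 .
\]
If $m_0\ge1/16$, the choice $t=1/(16m_0)$ gives $d\ge1/64$, which is excluded.
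Hence $m_0<1/16$ and we may take $t=1$. This gives first $m_0\le4d$ and then
$m_0\le2d+128d^2$. The result follows from \eqref{mt}.
\end{proof}

\section{Proofs}\label{S:pf}

We first construct the coupling with full tables as the seed and prove
\eqref{t2} and \eqref{t1}. Then we shorten the seed and bound the running time.

By adding constant coordinates we may assume that $N=2^L$ with $L\ge2$. Put
\begin{equation}\label{par}
 R_0=2+\tfrac1{36}\log L,\qquad R=2+L^{2/3},
\end{equation}
and let $M_0,\beta_0$ and $M,\beta$ be the corresponding numbers from
Section~\ref{S:races}. Note that $M_0\le M$, $M_0\le CL^{1/12}$ and
$L\beta\le CL^{-1/3}$.

A \emph{block} of height $h$ is a dyadic interval of $[N]$ with $2^h$ elements.
Blocks of height $0$ are \emph{leaves}; any other block $B$ has a left half
$B_1$ and a right half $B_2$. Define label sets by
\[
 \cA_B=\Sigma\times[M_0]\ \text{ for a leaf},\qquad
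 \cA_B=\cA_{B_1}\times\cA_{B_2}\times[M]\ \text{ otherwise}.
\]
A label $a\in\cA_B$ contains one leaf label for each $i\in B$, and so it spells
a word $x(a)\in\Sigma^B$. Each block has its own table, on $\Sigma$ or on
$\cA_{B_1}\times\cA_{B_2}$ respectively, and there is one final table on
$\cA_{[N]}$. All tables are independent.

Let $P$ be a probability measure on $\Sigma^N$. Let $y$ be a word on the
coordinates to the left of $B$ that has positive probability, and let $P^{B,y}$
be the conditional law of the coordinates in $B$ given $y$. We define a random
probability vector $w^{B,y}$ on $\cA_B$, using the table of $B$ for the
pruning. For a leaf, $w^{B,y}=\Phi_{R_0}(P^{B,y})$. Otherwise
\begin{equation}\label{rec}
 w^{B,y}=\Phi_R(\tilde w),\qquad
 \tilde w_{a,b}=w^{B_1,y}_a\,w^{B_2,\,yx(a)}_b ,
\end{equation}
where $\tilde w_{a,b}=0$ if $w^{B_1,y}_a=0$. Pruning never gives weight to a
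label of weight $0$, so only words of positive probability occur. Finally, let
$w=w^{[N],\emptyset}$, run a race with the final table, and put
\[
 X(P)=x\bigl(W(w)\bigr).
\]

\begin{lemma}\label{Lmain}
\begin{enumerate}
\item[(i)] For all $B$, $y$ and $z\in\Sigma^B$,
\begin{equation}\label{unb}
 \E\sum_{a:\,x(a)=z}w^{B,y}_a=P^{B,y}(z).
\end{equation}
In particular, $X(P)$ has law $P$.
\item[(ii)] Let $P_t$ be continuous on $[0,1]$, and continuously differentiable
with constant support on $(0,1)$. Let $w(t)$ be the vector $w$ for $P_t$. Then
\begin{equation}\label{length}
 \P\bigl(X(P_0)\ne X(P_1)\bigr)\le\int_0^1\E\Gamma(w(t))\,dt .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i): Use induction on the height and Lemma~\ref{Lprune}(i). The two factors in
\eqref{rec} are built from disjoint sets of tables, and the table of $B$ is
independent of both.

(ii): By Lemma~\ref{Lprune} and induction, every $w^{B,y}(t)$ is almost surely a
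path on each interval $[\delta,1-\delta]$, and it is almost surely
differentiable at each fixed $t\in(0,1)$. Lemma~\ref{Lwin}, applied given the
tables of the blocks, and Fubini's theorem give \eqref{length} with $P_\delta$
and $P_{1-\delta}$ in place of $P_0$ and $P_1$.

If $P_0(y)>0$, then $w^{B,y}(t)\to w^{B,y}(0)$ almost surely as $t\to0$. This
follows by induction from the continuity in Lemma~\ref{Lprune}(i). Indeed, in
\eqref{rec} either the first factor tends to $0$, or $P_0(yx(a))>0$ and both
factors converge. Hence almost surely $X(P_t)=X(P_0)$ for all small $t$. The
same holds at $t=1$, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of \eqref{t2}]
Let $P_t$ be as in Lemma~\ref{Lmain}(ii), and fix $t\in(0,1)$. We claim that for
a block of height $h$,
\begin{equation}\label{fisher}
 \E I(w^{B,y})\le\kappa_hI(P^{B,y}_t),\qquad
 \kappa_h=(1+2\beta_0)(1+2\beta)^h .
\end{equation}
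For a leaf this is \eqref{info}. For $h\ge1$, the score of $\tilde w$ at $(a,b)$
is the sum of the scores of its two factors, and the second has mean $0$ for
each $a$. Thus
\[
 I(\tilde w)=I(w^{B_1,y})+\sum_aw^{B_1,y}_a\,I(w^{B_2,\,yx(a)}).
\]
By independence, \eqref{unb} and the induction hypothesis,
\[
 \E I(\tilde w)\le\kappa_{h-1}\Bigl(I(P_t^{B_1,y})
 +\sum_zP_t^{B_1,y}(z)\,I(P_t^{B_2,yz})\Bigr)=\kappa_{h-1}I(P_t^{B,y}).
\]
Applying \eqref{info} given $\tilde w$ proves \eqref{fisher}.

Now \eqref{gamma} with $f=0$ gives
$\E\Gamma(w(t))\le\bigl(\kappa_LI(P_t)/2\bigr)^{1/2}$, and $\kappa_L=1+\eps_N$
by \eqref{par} and Lemma~\ref{Lb}. Given $P\ne Q$, let
$\phi=\arccos H(P,Q)\in(0,\pi/2]$, and let $\sqrt{P_t}$ run at constant speed
along the great circle arc from $\sqrt P$ to $\sqrt Q$ on the unit sphere of
$\ell_2(\Sigma^N)$. Then
$I(P_t)=4\bigl\|\frac d{dt}\sqrt{P_t}\bigr\|_2^2=4\phi^2$, and \eqref{length}
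yields
\[
 \P\bigl(X(P)\ne X(Q)\bigr)\le\sqrt{2\kappa_L}\,\phi .
\]
Finally, $\phi=2\arcsin\bigl(\dH(P,Q)/\sqrt2\bigr)\le\frac\pi2\dH(P,Q)$.
\end{proof}

\begin{proof}[Proof of \eqref{t1}]
Let $P_t$ be the path in Lemma~\ref{Lpath}. We shall show that
\begin{equation}\label{local}
 \E\Gamma(w(t))\le(1+\eps_N)\norm{\dot P_t},\qquad 0<t<1 .
\end{equation}
With \eqref{length} and Lemma~\ref{Lpath}, this proves \eqref{t1} when
$\dtv(P,Q)<1/64$. Otherwise \eqref{t1} is trivial if $C\ge64^2$.

Fix $t$. The vectors $w^{B,y}=w^B$ do not depend on $y$, and $\tilde w$ is the
product of $w^{B_1}$ and $w^{B_2}$. Let $s_i$ be the score of the $i$-th factor
of $P_t$. Let $Y$ and $Y^*$ be independent with law $P_t$, and put
\[
 \Delta_i=s_i(Y_i)-s_i(Y_i^*),\qquad
 \Lambda=\E\Bigl(\sum_i\Delta_i^2\Bigr)^{1/2}.
\]
We have $\E|\sum_is_i(Y_i)|=\norm{\dot P_t}$. The $\Delta_i$ are independent and
symmetric, so Khinchine's inequality gives
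\begin{equation}\label{khin}
 \Lambda\le C\E\Bigl|\sum_i\Delta_i\Bigr|\le C\norm{\dot P_t}.
\end{equation}

Write $a_{ik},j_{ik},v_{ik},\theta_{ik}$ for the quantities in the pruning at
the leaf $i$, and let
\[
 \Delta_{ik}=s_i(a_{ik})-s_i(a_{i,M_0+1}),\qquad
 f_i(a_{ik},j_{ik})=s_i(a_{ik})+\theta_{ik}\Delta_{ik},\qquad k\le M_0 .
\]
Put $f_i=0$ on the other leaf labels. By \eqref{score}, $f_i$ differs from the
score of $w^{\{i\}}$ by a constant on its support. For $a\in\cA_B$, let
$f_B(a)$ be the sum of the $f_i$, $i\in B$, evaluated at the leaf labels
contained in $a$. We apply \eqref{gamma} to $w=w^{[N]}$ and $f=f_{[N]}$, and
estimate its two terms.

\emph{The first term.} Let $\cF$ be the $\sigma$-field generated by the tables
of the leaves. Choose a label $a$ with law $w$. The proof of \eqref{unb} shows
that, given $\cF$, its leaf labels are independent with laws $w^{\{i\}}$. By
\eqref{poisson}, $f(a)$ therefore has the same distribution as
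\[
 \sum_is_i(Y_i)+\sum_i\Theta_i\Delta_i ,
\]
where the $\Theta_i$ are independent of each other and of $(Y,Y^*)$, and
$\E\Theta_i^2=\E\sum_kv_{ik}\theta_{ik}^2\le\beta_0$. Inserting random signs and
using Jensen's inequality twice,
\[
 \E\Bigl|\sum_i\Theta_i\Delta_i\Bigr|
 \le\E\Bigl(\sum_i\Theta_i^2\Delta_i^2\Bigr)^{1/2}\le\sqrt{\beta_0}\,\Lambda .
\]
Hence
\begin{equation}\label{first}
 \E\sum_aw_a|f(a)|\le\norm{\dot P_t}+C\Lambda/R_0 .
\end{equation}

\emph{The second term.} Let $\sigma^B$ be the score of $w^B$, and let
$D_B=\sum_{i\in B}I(w^{\{i\}})$. For a block of height $h$,
\begin{align}
 \E\bigl(I(w^B)\mid\cF\bigr)&\le(1+2\beta)^hD_B,\notag\\
 \E\bigl(\Var_{w^B}(\sigma^B-f_B)\mid\cF\bigr)&\le h\beta(1+2\beta)^hD_B .
 \label{noise}
\end{align}
Both statements hold for $h=0$. Both variances are additive when $w^{B_1}$ and
$w^{B_2}$ are multiplied, so the induction step follows from \eqref{info} and
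\eqref{var}.

It remains to estimate $D_{[N]}$. Taking the second moment of $f_i$ about
$s_i(a_{i,M_0+1})$,
\[
 I(w^{\{i\}})\le\sum_{k=1}^{M_0}v_{ik}(1+\theta_{ik})^2\Delta_{ik}^2 .
\]
The coefficients $v_{ik}(1+\theta_{ik})^2$ are independent of all the
$\Delta_{ik}$, and have expectation at most $2+\beta_0\le C$. For each $k$, the
vector $(\Delta_{ik})_i$ is distributed as $(\Delta_i)_i$. Jensen's inequality,
applied given the $\Delta_{ik}$, thus yields
\[
 \E D_{[N]}^{1/2}\le C\E\Bigl(\sum_k\sum_i\Delta_{ik}^2\Bigr)^{1/2}
 \le CM_0\Lambda .
\]
By \eqref{noise} and Jensen's inequality,
\begin{equation}\label{second}
 \E\bigl(\Var_w(\sigma^{[N]}-f)\bigr)^{1/2}\le C(L\beta)^{1/2}M_0\Lambda
 \le CL^{-1/12}\Lambda .
\end{equation}
Now \eqref{local} follows from \eqref{gamma}, \eqref{first}, \eqref{second} and
\eqref{khin}.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{T1} and \ref{T2}]
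We compute $w^{B,y}$ by the recursion \eqref{rec}, storing only nonzero
entries.

\emph{The number of races.} A call at $B$ makes one call at $B_1$ and at most
$M$ calls at $B_2$. So each block is called at most $K=(M+1)^L$ times. The
vector $w^{B,y}$ depends on $y$ only through $P^{B,y}$. By storing the results,
we may therefore take $K=1$ for product measures and $K=q$ for Markov chains.
Each race involves at most $\max(M^2,q)$ labels and at most $M+1$ arrivals for
each. Thus one run reads at most
\[
 k=K(M^2+q)(M+1)
\]
of the increments $T_{a,j}-T_{a,j-1}$ in each table, where $T_{a,0}=0$.

\emph{The seed.} Encode the positions $(a,j)$ of a table as distinct positive
integers $\ell$. For a block of height $h$ these need $O(2^h\log(qM))$ binary
digits. Replace the increment at position $\ell$ by $-\log u(\ell)$, where
\[
 u(\ell)=\sum_{i=0}^{2k-1}\xi_i\ell^i\bmod1
\]
and the $\xi_i$ are independent and uniform on $[0,1)$, with separate $\xi_i$
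for each table. The binary digits of all the $\xi_i$ form the new seed. A
Vandermonde matrix on distinct integers is a nonsingular integer matrix, so it
maps the uniform measure on the torus to itself. Hence any $2k$ values
$u(\ell)$ are independent and uniform.

Consider two runs, with inputs $P$ and $Q$ in the family. Order the tables so
that each block comes after its sub-blocks and after the blocks to its left,
with the final table last. The positions that the two runs read in a table are
determined by what they read in earlier tables, and there are at most $2k$ of
them. By induction along this order, the values read have the same joint law as
with full tables. In particular, the law of the pair $(X(P),X(Q))$ is unchanged.
So the marginals are still exact, and \eqref{t1} and \eqref{t2} still hold.

\emph{The precision.} Let $\gamma=(\eta/(Nk))^{C}$ with $C$ large. By
\eqref{poisson} and a union bound, the following hold with probability at least
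$1-\eta$. Every $u(\ell)$ that is read lies in $[\gamma,1-\gamma]$. In every
race, the arrivals that are kept, the threshold arrival and the next one among
those read are at most $1/\gamma$, and are at least $\gamma$ apart from each
other and from $0$.

Assume these events. In a pruning, the relevant leading values of $w_a/T_{a,j}$
are then at least $\gamma^3$ apart, and $Z\ge(1-U_1)^2\ge\gamma^4$. The Lipschitz
constant of $g$ is at most $Ce^{4R}\le\gamma^{-1}$. Consequently an absolute
error $\delta\le\gamma^{C}$ in the input vector and in the values $u(\ell)$ does
not change which pairs are selected, and causes an error at most
$\delta\gamma^{-C}$ in their weights. The same applies to the choice of the
final winner. There are $L+2$ levels, so arithmetic with
$b=CL\log(1/\gamma)$ binary digits returns $X(P)$ exactly.

\emph{The total time.} To compute $u(\ell)$ to $b$ digits at height $h$ we need
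$b+O(k2^h\log(qM))$ digits of each $\xi_i$. With fast integer multiplication,
all the work at one block of height $h$ takes $2^h(kLb)^C$ bit operations. There
are $N2^{-h}$ such blocks, so the total is $N\bigl(kL\log(1/\eta)\bigr)^C$. Since
$M=\exp(O(L^{2/3}))$, this gives the stated times.
\end{proof}

\begin{remark}\label{Rpar2}
The choice $R_0=2$, $R=2+\sqrt L$ keeps $\kappa_L$ and $M_0(L\beta)^{1/2}$
bounded. It gives the bound $C\dtv$ for product measures in time
$q^CNe^{C\sqrt{\log N}}$, and the bound $C\dH$ for all measures in time
$q^C\exp(C\log^{3/2}N)$. If $R_0=R$ is constant, the time is $q^CN^{CR}$ and
$\kappa_L\le CN^{C/R^2}$. This proves the claims in Remark~\ref{Rpar}.

One may also use $R=2+h/20$ at height $h$. The corresponding values of $\beta$
are summable, while a race at height $h$ costs $O(2^{0.7h})$ steps. For product
measures this gives the bound $C\dtv$ with only $O(qN)$ operations on real
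numbers and look-ups in the full tables.
\end{remark}

\begin{proof}[Proof of Corollary \ref{Cgraph}]
Apply Theorem~\ref{T1} to the $N=\binom n2$ edge indicators. The probability
that the graphs differ lies between $\dtv$ and $C\dtv$, which gives (i). For
(ii), condition on $(\pp,\pp')$. By the multiplicativity of $H$,
\[
 \dtv^2\le2\dH^2
 =2\Bigl(1-\prod_{i<j}\bigl(1-\tfrac12\rho(p_{ij},p'_{ij})\bigr)\Bigr)
 \le\sum_{i<j}\rho(p_{ij},p'_{ij}),
\]
and the result follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cround}]
Let $P_x$ be the product measure on $\{0,1\}^N$ under which bit $i$ equals $1$
with probability $\sin^2(\pi x_i)$. Let $Y(x)=X(P_x)$, and define
\[
 r(x)_i=\begin{cases}\lfloor x_i\rfloor,&Y(x)_i=1,\\
 \lfloor x_i+\frac12\rfloor,&Y(x)_i=0.\end{cases}
\]
Clearly $\norm{r(x)-x}_\infty<1$. Since $P_x$ is periodic in $x$, also
$r(x+z)=r(x)+z$.

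The Hellinger integral of the $i$-th factors of $P_x$ and $P_y$ is at least
$\cos\pi(x_i-y_i)$. Hence $\dH(P_x,P_y)^2\le\frac12\pi^2\norm{x-y}_2^2$ and
$\dtv(P_x,P_y)\le\pi\norm{x-y}_2$.

Suppose that $Y(x)=Y(y)$ but $r(x)_i\ne r(y)_i$. Then either $Y(x)_i=1$ and an
integer lies between $x_i$ and $y_i$, or $Y(x)_i=0$ and a half-integer does.
Each case has probability at most $\pi^2(x_i-y_i)^2$. Together with \eqref{t1},
this gives
\[
 \P\bigl(r(x)\ne r(y)\bigr)\le(2\pi+\eps_N)\norm{x-y}_2+C\norm{x-y}_2^2 .
\]
Dividing the segment from $x$ to $y$ into many equal pieces removes the
quadratic term and proves \eqref{round}.

The set $F$ is measurable, and its integer translates partition $\bbR^N$. By
periodicity, for $z\in\bbR^N$,
\[
 |F\mathbin\triangle(F-z)|=2\,\bigl|\{x\in[0,1)^N:r(x+z)\ne r(x)\}\bigr|,
\]
which has expectation at most $C\norm z_2$ by \eqref{round}. We use the
following form of Cauchy's formula \cite{Galerne}. For a measurable set $F$ of
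finite volume and a unit vector $e$, the limit
\[
 V_e=\lim_{h\downarrow0}h^{-1}|F\mathbin\triangle(F-he)|\in[0,\infty]
\]
exists, and the surface area of $F$ is $\int V_e\,de\big/\!\int|e_1|\,de$, where
$de$ is the uniform probability measure on the sphere. By Fatou's lemma,
$\E V_e\le C$ for every $e$. Since $\int|e_1|\,de\ge1/(C\sqrt N)$, the expected
surface area is at most $C\sqrt N$.
\end{proof}

\end{document}
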